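# Breaking the Log-Squared Barrier for Online Metric Matching, with Few Predictions or None

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shin and Vajanopath showed that online metric matching with one action prediction every $k$ rounds admits a randomized algorithm of expected cost $O(\log n\log k)\cdot(\mathsf{OPT}+\eta)$, where $n$ is the number of servers and $\eta$ is the prediction error. They asked whether the dependence on $n$ can be removed. We replace their factor by $O((\log k)^{3/2}(\log\log k)^2)$ on every metric space, and we make the competitive ratio polylogarithmic, rather than linear, in $\eta/\mathsf{OPT}$. Without predictions our algorithm is $O((\log n)^{3/2}(\log\log n)^2)$-competitive, which improves the $O(\log^2 n)$ bound of Bansal, Buchbinder, Gupta and Naor for the classical problem. The algorithm maintains optimal matchings under randomly perturbed costs, and it partitions the metric only at scales where balls grow slowly.

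## 1 Introduction

In *online metric matching*, $n$ servers lie at known points of a metric space, and $n$ requests are revealed one by one. Each request must at once be given a server of its own, and the choice is final. The cost is the total distance between requests and their servers. It is compared with the cost $\mathsf{OPT}$ of the best matching in hindsight.

The optimal deterministic competitive ratio is $2n-1$ (Kalyanasundaram & Pruhs, 1993; Khuller et al., 1994). For randomized algorithms, Meyerson et al. (2006) obtained $O(\log^3 n)$, and Bansal et al. (2014) obtained $O(\log^2 n)$. The latter bound loses one logarithm by embedding the metric into a tree and another on the tree, and both steps are tight in isolation. The best lower bound is $\Omega(\log n)$, and recent work still lists this gap as a major open question (Bansal et al., 2026; Gor et al., 2026).

*Learning-augmented algorithms* use predictions to get around such bounds. Antoniadis et al. (2023) studied *action predictions*, which guess the set of servers that an optimal matching has used so far. Since predictions can be costly, Im et al. (2022) and Sadek & Eliáš (2024) asked how sparingly they can be used.

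Shin & Vajanopath (2026) took up this question for matching. With one prediction every $k$ rounds and total error $\eta$, their randomized algorithm has expected cost
$$\min\{O(\log n\log k)\cdot(\mathsf{OPT}+\eta),\ O(\log^2 n)\cdot\mathsf{OPT}\}.$$
They proved an $\Omega(\log k)$ lower bound for $\eta=0$, and left open whether some guarantee depends on $k$ alone.

**Our Contributions.** We settle that question and improve both terms of the minimum. Write
$$\psi(x):=(\log x)^{3/2}(\log\log x)^2 .$$
In asymptotic bounds, logarithms are understood to be at least $1$.

**Theorem 1.1.** *For every $k\in\mathbb N$ and every metric space, there is a randomized algorithm that receives one prediction every $k$ rounds and has expected cost at most*
$$O(1)\cdot\min\Big\{\psi(k)\,(\mathsf{OPT}+\eta),\ \ \psi(\kappa)(\log\log\kappa)^2\,\mathsf{OPT},\ \ \psi(n)\,\mathsf{OPT}\Big\},$$
*where $\kappa:=k(1+\eta/\mathsf{OPT})$. The middle term is omitted if $\mathsf{OPT}=0$.*

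The first two terms do not involve $n$. By the second, even an error of $\mathrm{poly}(k)\cdot\mathsf{OPT}$ leaves the ratio at $(\log k)^{3/2+o(1)}$. The third term needs no predictions.

**Theorem 1.2.** *Online metric matching has a randomized $O((\log n)^{3/2}(\log\log n)^2)$-competitive algorithm on every metric space.*

To our knowledge, this is the first $o(\log^2 n)$ bound for general metrics.

We start from the permutation algorithm of Kalyanasundaram & Pruhs (1993) and Khuller et al. (1994), which tracks an optimal matching of the requests seen so far. We perturb its costs by one random Lipschitz function per distance scale. Integration by parts then bounds the expected movement at each scale by the perturbed optimum. Handling $\ell$ scales at once thus loses a factor of $\ell$, in addition to a factor of about $\log k$ for the perturbation.

There can be $\log k$ relevant scales, so we split them into windows of about $\ell$ scales and run one perturbed algorithm per window. Passing from one window to the next requires a partition of the metric. In each window, every point has a scale at which the logarithmic growth of its balls is only about $\sigma=(\log k)/\ell$, and we cut at such a scale. The cuts cost about $\sigma^3$ in total. Balancing $\ell\log k$ against $\sigma^3$ gives the exponent $3/2$.

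Several ingredients come from earlier work:

- Stabilizing an optimizer by exponential noise follows Kalai & Vempala (2005). Our noise resembles the exponential shifts of Miller et al. (2013).
- Our partitions use the random ordering of Calinescu et al. (2005), the truncated exponential radii of Bartal (1996), and the telescoping growth rates of Fakcharoenphol et al. (2004).
- Looking only as far as the $k$-th nearest neighbor is the idea behind the local embeddings of Abraham et al. (2015).
- Inside clusters we use random reassignment, as Bansal et al. (2014) do. Like Gor et al. (2026), we favor nearby reassignments.
- We fill the gaps between predictions with the virtual predictions of Shin & Vajanopath (2026).

Appendix A covers other related work.

## 2 Preliminaries

**Online Metric Matching.** Let $S$ be the set of servers, $d$ the metric, and $r_1,r_2,\dots$ the requests, which are fixed in advance by an oblivious adversary. Distinct servers may share a location. We also allow fewer requests than servers; $\mathsf{OPT}$ is then the least cost of matching all requests.

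For multisets $A,B$ of equal size, $\mathsf{dist}(A,B)$ is the least cost of a perfect matching between them. It obeys the triangle inequality and is unchanged if the same multiset is added to both sides. We write $A+r$ for $A$ with one copy of $r$ added.

**Parsimonious Action Predictions.** Fix an optimal matching. Let $o(r)$ be the server it gives to $r$, and let $O_t:=\{o(r_1),\dots,o(r_t)\}$. In every round $t$ divisible by $k$, the algorithm receives a set $P_t\subseteq S$ of size $t$. Its error is $\eta_t:=\mathsf{dist}(P_t,O_t)$, and $\eta$ is the sum of these errors.

**Schedules.** A *schedule* is a sequence of sets $A_0,A_1,\ldots\subseteq S$ with $|A_t|=t$, computed online. The sets need not be nested. Its *length* up to round $t$ is
$$\mathsf{len}_t(A):=\sum_{u\le t}\mathsf{dist}(A_u,A_{u-1}+r_u),$$
and $\mathsf{len}(A)$ is its final length. The triangle inequality gives
$$\mathsf{dist}(A_t,\{r_1,\dots,r_t\})\le\mathsf{len}_t(A).\tag{1}$$
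By the Follow-the-Prediction lemma below, it is enough to construct short schedules.

**Lemma 2.1** (Antoniadis et al., 2023). *Every schedule $A$ can be turned into an online matching of cost at most $\mathsf{len}(A)$.*

**Combination Algorithm.** We use two standard facts about switching between schedules, in the spirit of Fiat et al. (1994). All three lemmas of this section are proved in Appendices B and C.

**Lemma 2.2.** *A schedule that copies $A^{(1)},\dots,A^{(p)}$ on consecutive intervals of rounds ending at $t_1<\dots<t_p$ has length at most $2\sum_i\mathsf{len}_{t_i}(A^{(i)})$.*

**Lemma 2.3.** *Given finitely many schedules $A^{(i)}$ and weights $\nu_i>0$ with $\sum_i1/\nu_i\le3$, there is a schedule whose length is always at most $24\min_i\nu_i\,\mathsf{len}(A^{(i)})$.*

## 3 Algorithms

Both theorems of the introduction follow from one prediction-free statement.

**Theorem 3.1.** *Let the number of requests be at most a known bound $k$, and let the number of servers be arbitrary. There is a randomized schedule of expected length $O(\psi(k))\cdot\mathsf{OPT}$.*

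Section 3.1 analyzes the perturbed permutation algorithm, and Section 3.2 builds the partitions. Section 3.3 combines them to prove Theorem 3.1. Section 3.4 adds predictions.

Throughout, $X$ is a set of servers and $B(x,a):=\{y\in X:d(x,y)\le a\}$.

### 3.1 Perturbed Permutation Algorithm

For $m\ge1$, let $\Lambda_m:=2\ln(m+1)$, and let $p_m(u):=e^{-u}/(1-e^{-\Lambda_m})$, a density on $[0,\Lambda_m]$. Then
$$p_m'=-p_m,\qquad \sum_{m\ge1}p_m(\Lambda_m)=\sum_{m\ge1}\frac1{m(m+2)}<1.\tag{2}$$

A *layer* is a random function on $X$ of the form
$$q(x)=\max_{1\le m\le M}\big(\alpha_m\xi_m+v_m(x)\big).$$
Here the $\xi_m\sim p_m$ are independent. The *amplitudes* $\alpha_m>0$ and the *offsets* $v_m(x)\in\mathbb R\cup\{-\infty\}$ are fixed, and every $x$ has a finite offset. The maximizing index is almost surely unique. We call it the *color* $\mathrm{col}(x)$.

Suppose requests arrive at points of $X$. Each request $r$ has a set of allowed servers in $X$ and a positive penalty. Let $Q$ be a sum of independent layers, and let $D$ be a fixed function such that
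$$c(r,s):=D(r,s)+Q(r)-Q(s)\ge0$$
for all values of the noise. A *solution* matches some requests to distinct allowed servers, paying $c$ for each pair. It drops the other requests and pays their penalties.

The *perturbed permutation algorithm* maintains an optimal solution for the requests seen so far. Dropping a request is the same as matching it to a private server. Hence an optimal solution for round $t$ is obtained from the previous one by augmenting along a path from $r_t$. There are two outcomes.

- The request $r_t$ is *accepted*. The set of matched requests gains $r_t$, and the set of used servers gains one server $s_t$.
- The request $r_t$ is *rejected*. The set of used servers is unchanged, and one more request, possibly $r_t$, is dropped.

**Lemma 3.2.** *Suppose that the final optimal solution costs at most $\Gamma$ for all values of the noise. Then, for each layer,*
$$\mathbb E\Big[\sum_{t\text{ accepted}}\alpha_{\mathrm{col}(r_t)}\,\mathbf 1[\mathrm{col}(s_t)\ne\mathrm{col}(r_t)]\Big]\le2\Gamma .$$

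*Proof.* Let $G_t$ be the optimal cost after round $t$, and let $f_t:=G_t-G_{t-1}$. All costs are nonnegative, so $f_t\ge0$. Also $\sum_tf_t\le\Gamma$. Let $y_t$ be $s_t$ if $r_t$ is accepted, and the newly dropped request otherwise.

Fix an index $m$ of the given layer $q$, and fix all noise variables except $u=\xi_m$. The cost of every solution is continuous and piecewise linear in $u$. For all but finitely many $u$, the derivative of $G_t$ therefore equals that of the cost of any optimal solution, and $\partial_uq(x)=\alpha_m\mathbf 1[\mathrm{col}(x)=m]$. Comparing the solutions of rounds $t$ and $t-1$ gives
$$f_t'(u)=\partial_uq(r_t)-\partial_uq(y_t).$$

The values of $u$ with $\mathrm{col}(r_t)=m$, if there are any, form an interval from some $\theta$ to $\Lambda_m$. On it, $f_t'=\alpha_m\mathbf 1[\mathrm{col}(y_t)\ne m]$. Since $f_t\ge0$ and $p_m'=-p_m$, integration by parts yields
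$$\int_\theta^{\Lambda_m}f_t'\,p_m\le f_t(\Lambda_m)\,p_m(\Lambda_m)+\int_\theta^{\Lambda_m}f_t\,p_m .$$
Averaging over the other variables,
$$\alpha_m\Pr[\mathrm{col}(r_t)=m\ne\mathrm{col}(y_t)]\le p_m(\Lambda_m)\,\mathbb E[f_t\mid\xi_m=\Lambda_m]+\mathbb E\big[f_t\,\mathbf 1[\mathrm{col}(r_t)=m]\big].$$
Now sum over $t$ and $m$. By (2), the first terms on the right add up to at most $\Gamma$. The second terms add up to $\mathbb E[\sum_tf_t]\le\Gamma$. ∎

We next construct layers whose colors detect moves of a given length.

**Lemma 3.3.** *Let $w>0$. There are layers with all amplitudes equal to $w$ and the following properties. The Lipschitz bounds hold for all values of the noise, and the claims about colors hold almost surely.*

*(a) If $X$ is known, points with $w<d(x,y)\le2w$ have different colors, and*
$$|q(x)-q(y)|\le128\,(1+\gamma(x)+\gamma(y))\,d(x,y),\qquad \gamma(x):=\ln\frac{|B(x,5w)|}{|B(x,w/32)|}.$$

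*(b) If at most $k^2$ points are revealed one at a time, then $q(x)$ can be computed when $x$ is revealed. Revealed points with $d(x,y)>w$ have different colors, and $|q(x)-q(y)|\le32\Lambda_{k^2}\,d(x,y)$.*

*Proof.* Let $b:=w/32$. In both parts we take
$$q(x):=w\cdot\max_m\big(\xi_m-\Lambda_m-h(x)\varphi_m(x)\big),$$
where each $\varphi_m$ is $(1/b)$-Lipschitz with values in $[0,1]$. We ensure that each $x$ has an index $m$ with $\varphi_m(x)=0$ and $\Lambda_m\le h(x)$. The term of this index is at least $-h(x)$, and almost surely larger. A term with $\varphi_m(x)=1$ is at most $-h(x)$. Such terms can thus be ignored, and $\varphi_{\mathrm{col}(x)}(x)<1$ almost surely.

(a) Scan the points $x$ by decreasing $|B(x,w/16)|$. Make $x$ a center if no earlier center is within distance $w/8$. Label each new center with the least positive integer not used by an earlier center within distance $3w$. Every point $y$ has a center $z$ within distance $w/8$ that was scanned no later than $y$. Let $\chi(y)$ be the label of $z$.

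The balls of radius $w/16$ around centers are disjoint, and those of the centers scanned no later than $z$ are at least as large as $B(y,w/16)$. Hence $\chi(y)\le|B(y,4w)|/|B(y,w/16)|$. It follows that
$$\chi(y)\le e^{\gamma(x)}\quad\text{and}\quad\Lambda_{\chi(y)}\le2(1+\gamma(x))\qquad\text{whenever }d(x,y)\le b.$$

Define
$$\varphi_m(x):=\min\{1,\ d(x,\chi^{-1}(m))/b\},\qquad h(x):=\max_y\Lambda_{\chi(y)}\max\{0,\ 1-d(x,y)/b\}.$$
The index $m=\chi(x)$ meets the requirement above. With $H:=2(1+\gamma(x)+\gamma(y))$, we have $h(y)\le H$ and $|h(x)-h(y)|\le H\,d(x,y)/b$. So $|q(x)-q(y)|\le2wH\,d(x,y)/b$, which is the stated bound.

A point of color $m$ is within distance $b+w/8<w/4$ of a center labeled $m$. Two points of the same color are therefore at distance less than $w/2$ or more than $5w/2$.

(b) Let $z_1,z_2,\dots$ be the points in order of appearance. Put $h\equiv\Lambda_{k^2}$ and, with $d(x,\emptyset)=\infty$,
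$$\varphi_m(x):=\min\Big\{1,\ \max\Big\{0,\ \frac{d(x,z_m)}b-1,\ 1-\frac{d(x,\{z_1,\dots,z_{m-1}\})}b\Big\}\Big\}.$$
If $z_m$ is the first point within distance $b$ of $x$, then $\varphi_m(x)=0$. If $z_m$ is revealed after $x$, then $\varphi_m(x)=1$, so later points do not affect $q(x)$. A point of color $m$ is within distance $2b$ of $z_m$, so points of the same color are within distance $4b<w$. The Lipschitz bound holds because $h$ is constant. ∎

### 3.2 Partitions at Scales of Slow Growth

Assume without loss of generality that $k\ge3$, and set
$$\sigma:=\lceil\sqrt{\ln k}\,\rceil,\qquad K:=32\sigma,\qquad\ell:=\sigma\lceil2\log_2K\rceil .$$
Suppose that $\rho_X>0$ satisfies $|B(x,\rho_X)|\le k$ for all $x\in X$. The *scales* are $w_j:=2^{-j}\rho_X/K$ for $j\in\mathbb Z$. For $j\ge0$, let $a_j:=w_j/K$ and define the *growth*
$$g_j(x):=\ln\frac{|B(x,Kw_j)|}{|B(x,a_j)|}.$$
With $p=\lceil2\log_2K\rceil$ we have $a_j\ge Kw_{j+p}$, so the growths telescope:
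$$\sum_{j\ge0}g_j(x)\le p\ln k\le\ell\sigma.\tag{3}$$
For $i\ge1$, the $i$-th *window* is $W_i:=\{2\ell(i-1),\dots,2\ell i-1\}$.

**Lemma 3.4.** *For each $i\ge1$, there is a random partition $\mathcal P_i$ of $X$ in which every cluster has a width in $\{w_j:j\in W_i\}$ and one of at most $2\ell e^\sigma$ types. Writing $\omega_i(x)$ for the width of the cluster of $x$, the following hold.*

1. *A cluster of width $\omega$ has diameter at most $\omega$ and at most $k$ points. It splits into at most $e^\sigma$ cells of diameter at most $\omega/\sigma$.*
2. *Distinct clusters of the same type have the same width $\omega$ and are more than $\sigma\omega$ apart.*
3. *For all $x,y\in X$,*
$$\mathbb E\big[(\omega_i(x)+\omega_i(y))\,\mathbf 1[\mathcal P_i\text{ separates }x,y]\big]=O\Big(1+\frac{\ln\ell}\ell\sum_{j\in W_i}g_j(x)\Big)\,d(x,y).$$

*Proof.* **Centers.** Fix $j\in W_i$. Call $x$ *$j$-slow* if $g_j(x)\le\sigma$, and let its *mass* be $\mu(x):=|B(x,a_j)|$. Scan the $j$-slow points by decreasing mass. Add a point to the set $Z_j$ of centers if no earlier center is within distance $2a_j$. The balls of radius $a_j$ around centers are disjoint. Every $j$-slow point is within distance $2a_j$ of a center whose mass is at least its own.

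Let $z$ be a center. Every center $z'\in B(z,(\sigma+1)w_j)$ satisfies
$$\mu(z')\ge e^{-\sigma}|B(z',Kw_j)|\ge e^{-\sigma}|B(z,(\sigma+2)w_j)|.$$
By disjointness, there are at most $e^\sigma$ such centers. We can thus label $Z_j$ greedily with at most $e^\sigma$ labels so that centers with equal labels are more than $(\sigma+1)w_j$ apart.

**Clusters.** All the following random choices are independent. For $j\in W_i$, draw $\beta_j\in[0,\ln\ell]$ with density proportional to $e^{-u}$, and let
$$U_j:=\{x:\ d(x,Z_j)\le(3+\beta_j/\ln\ell)\,a_j\}.$$
Draw $J$ uniformly from the first $\ell$ indices of $W_i$. Let $j(x)$ be the least $j\ge J$ with $x\in U_j$. It exists, because by (3) each $x$ is $j$-slow for one of the last $\ell$ indices of $W_i$.

For each $j$, draw a radius $\tau_j$ uniformly from $[w_j/4,w_j/2]$, and order $Z_j$ by independent exponential clocks of rates $\mu(z)$. Assign each $x$ with $j(x)=j$ to the first center of $Z_j$ within distance $\tau_j$. There is one, since $4a_j\le w_j/8$. The points assigned to $z\in Z_j$ form a cluster of width $w_j$. Its type is the pair consisting of $j$ and the label of $z$.

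Property 2 and the diameter bound are immediate, and the size bound follows from $w_j\le\rho_X$. To form cells, split a cluster according to the nearest center in $Z_j$. Each cell has diameter at most $8a_j\le w_j/\sigma$. The nearest centers all lie in $B(z,w_j)$, so there are at most $e^\sigma$ cells.

**Separation within one scale.** Let $\delta:=d(x,y)$. Condition on $J$ and the $\beta_j$, and suppose that $j(x)=j(y)=j$. There is a center $z_0\in Z_j$ within distance $4a_j$ of $x$ such that
$$\ln\big(|B(x,w_j)|/\mu(z_0)\big)\le g_J(x).$$
Indeed, if $x$ is $J$-slow, then $j=J$ and we can take $\mu(z_0)\ge\mu(x)$. Otherwise any center within distance $4a_j$ works, since the left side is at most $g_j(z_0)\le\sigma<g_J(x)$.

Suppose that $\delta\le w_j/8$. Then both points are within distance $\tau_j$ of $z_0$. List the other centers within distance $w_j/2$ of $\{x,y\}$ as $z_1,z_2,\dots$, by increasing distance to this pair. If $x$ and $y$ are separated, then the first center that reaches either point reaches only one of them. For this center to be $z_e$, the radius $\tau_j$ must lie in an interval of length at most $\delta$, and $z_e$ must precede $z_0,\dots,z_{e-1}$. So the separation probability is at most
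$$\frac{4\delta}{w_j}\sum_{e\ge1}\frac{\mu(z_e)}{\mu(z_0)+\dots+\mu(z_e)}\le\frac{4\delta}{w_j}\ln\frac{|B(x,w_j)|}{\mu(z_0)}\le\frac{4\delta}{w_j}\,g_J(x).$$
If instead $\delta>w_j/8$, then $\omega_i(x)+\omega_i(y)\le16\delta$. In either case, the contribution to the expectation in property 3 is $O(1+g_J(x))\,\delta$.

**Separation between scales.** It remains to consider the event $j(x)\ne j(y)$. If $x$ is $J$-slow, then $U_J$ contains $B(x,a_J)$, so this event requires $w_J<K\delta$. Averaged over $J$, this case contributes at most
$$\frac1\ell\sum_{j:\,w_j<K\delta}2w_j\le\frac{4K\delta}\ell=O(\delta).$$

Now condition on a value of $J$ for which $x$ is not $J$-slow. Let $j^*:=\min\{j(x),j(y)\}$, and let $\pi_j$ be the probability that $U_j$ meets $\{x,y\}$. The density of $\beta_j$ at $u\in[0,\ln\ell]$ equals $\Pr[\beta_j\ge u]+1/(\ell-1)$. The values of $\beta_j$ for which $U_j$ contains exactly one of $x,y$ form an interval of length at most $\delta\ln\ell/a_j$. On this interval the density is at most $\pi_j+1/(\ell-1)$. Since $\Pr[j^*\ge j]\,\pi_j=\Pr[j^*=j]$, the contribution is at most
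$$\sum_{j\in W_i,\ j\ge J}2w_j\Pr[j^*\ge j]\,\frac{\delta\ln\ell}{a_j}\Big(\pi_j+\frac1{\ell-1}\Big)\le2K\delta\ln\ell\,\Big(1+\frac{2\ell}{\ell-1}\Big).$$
This is $O(g_J(x)\ln\ell)\,\delta$, because $K=32\sigma<32g_J(x)$. Averaging over $J$ gives property 3. ∎

### 3.3 Construction of the Schedule

We assume for now that every request is located at a server, and that a number $\Delta>0$ with $\mathsf{OPT}\le\Delta$ is known. The schedule first routes each request to a set of servers, called its *region*. It then keeps the request assigned to some server of that region.

**Groups.** Join two servers if their distance is at most $\Delta$, and consider the connected components. No optimal edge leaves a component. For a server $x$, let $N(x)$ consist of the $k$ servers of its component nearest to $x$, or of the whole component if it is smaller. Let $\rho(x):=\max_{s\in N(x)}d(x,s)$. Then $\rho(x)\le k\Delta$, and $\rho$ is $1$-Lipschitz on each component.

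In this subsection we choose the optimal matching so that $o(r)\in N(r)$ for every request $r$. This is possible: if $o(r)\notin N(r)$, then one of the $k$ servers of $N(r)$ is unused, and it is no farther from $r$.

Draw $u$ uniformly from $[0,1)$. A *group* $X$ consists of the servers of one component that have $\rho(x)>0$ and share a value $e=\lfloor\log_2\rho(x)+u\rfloor$. Put $\rho_X:=2^{e-u-1}$. Then $2\rho_X\le\rho(x)<4\rho_X$ on $X$. In particular $B(x,\rho_X)\subseteq N(x)$, so Section 3.2 applies to $X$.

**Nodes.** Let $I:=1+\lceil(\log_2k)/\ell\rceil=O(\sigma)$. For each group $X$, draw the partitions $\mathcal P_1,\dots,\mathcal P_I$. The only *node* of depth $0$ is $X$. The nodes of depth $i$ are the nonempty intersections of nodes of depth $i-1$ with clusters of $\mathcal P_i$. Such a node inherits the width and the cells of its cluster. Widths at depth $I$ are at most $\rho_X/k^2\le\Delta/k$.

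We also set $\omega_0\equiv\sigma\rho_X$ and $W_0:=\{-j_0,\dots,-1\}$, where $j_0:=\lceil\log_2(K\sigma^2)\rceil$. The largest scale in use is $w^*:=w_{-j_0}\ge\sigma^2\rho_X$.

**Stages.** Each group has $I$ *stages*. Stage $i$ is a perturbed permutation algorithm with its own independent noise. A request $r$ has penalty $\omega_{i-1}(r)$, and its allowed servers are those of $N(r)$ in its node of depth $i-1$. The stage has the following layers.

- There is a *scale layer* of amplitude $w_j$ for every $j\in W_{i-1}\cup W_i$. For $j\ge0$ it comes from Lemma 3.3(a), where $\gamma\le g_j$. For $j<0$ it comes from Lemma 3.3(b), with each request $r$ in $X$ revealing the points of $N(r)\cap X$. These include the location of $r$.
- There is one *type layer*. Number the types of $\mathcal P_i$, and let $\alpha_m$ be the width of type $m$. Let $v_m(x)$ be $0$ if $x$ has type $m$, and $-\infty$ otherwise. The color of a point is then its type.

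Let $E_j(r,s)$ be the bound on $|q(r)-q(s)|$ that Lemma 3.3 gives at scale $w_j$. Let $\Lambda^*:=2\ln(2\ell e^\sigma+1)=O(\sigma)$. Stage $i$ uses
$$D_i(r,s):=\sum_{j\in W_{i-1}\cup W_i}E_j(r,s)+(\Lambda^*+1)(\omega_i(r)+\omega_i(s))\,\mathbf 1[\mathcal P_i\text{ separates }r,s].$$
For all values of the noise, its perturbed costs satisfy
$$\omega_i(s)\,\mathbf 1[\mathcal P_i\text{ separates }r,s]\le c(r,s)\le2D_i(r,s).\tag{4}$$

**Algorithm 1: Routing a request $r$.**

1. If $\rho(r)=0$, return $N(r)$.
2. For $i=1,\dots,I$, feed $r$ to stage $i$ of its group.
   - If $r$ is rejected, return $N(r)$ when $i=1$, and the node of depth $i-1$ containing $r$ when $i>1$.
   - Otherwise, let $s$ be the newly used server. If $d(r,s)>w^*$, return $N(r)$.
   - Otherwise, if $\mathcal P_i$ separates $r$ and $s$, return the node of depth $i$ containing $s$.
3. Return the node of depth $I$ containing $r$.

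**Assignment within regions.** Each request draws an independent ranking of its region once. A region $N(r)$ is ranked uniformly at random. In a node, each cell $F$ and each server $s$ draw independent standard exponential variables $\zeta_F$ and $\zeta_s$. A server $s\in F$ has *score* $\zeta_F+\zeta_s/\sigma$, and higher scores rank first.

Order the requests with node regions by decreasing depth, followed by those with regions $N(r)$. Break ties by arrival time. In round $t$, the first $t$ requests pick servers afresh in this order. Each takes the best server of its region that has not yet been taken. The schedule outputs the set $A_t$ of picked servers.

The *travel* of a request is its distance to the first server it picks, plus the distances between its picks in consecutive rounds. Matching each request's old position to its new one shows that $\mathsf{len}(A)$ is at most the total travel.

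**Lemma 3.5.** *Every request can always pick a server. Conditioned on all the regions, the expected travel of $r$ is $O(\sigma^2\rho(r))$ if its region is $N(r)$. It is at most $d(r,C)+O(\sigma\omega)$ if its region is a node $C$ of width $\omega$.*

*Proof.* Let $C$ be a node of depth $i\ge1$. Every request routed to $C$ or to a descendant of $C$ was accepted by stage $i$ with a newly used server in $C$. These servers are distinct, so there are at most $|C|$ such requests. Only they can take servers of $C$ ahead of a request routed to $C$.

A region $N(r)$ either has $k$ servers or is a whole component. A component has at least as many servers as requests, and no request is routed out of its component. So a pick is always possible.

By induction along the picking order, inserting a new request adds exactly one server to the set taken by any prefix containing it. Hence the set of servers available to $r$ loses at most one server per round and never gains one. This sequence of sets is independent of the ranking of $r$.

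Consider a uniform ranking. Removing one of $z$ available servers moves $r$ with probability $1/z$. There are at most $k$ removals, so $r$ makes at most $1+\ln k$ moves in expectation. Each has length at most $2\rho(r)$, which gives the first bound.

Now consider a node. Suppose that a server $s$ in cell $F$ is removed, and let $f\ge0$ be the resulting drop in the best available score. Almost surely,
$$\frac{\partial f}{\partial\zeta_s}=\frac1\sigma\mathbf 1[r\text{ moves}],\qquad\frac{\partial f}{\partial\zeta_F}=\mathbf 1[r\text{ moves to another cell}].$$
For a standard exponential variable $\zeta$, integration by parts gives $\mathbb E[\partial f/\partial\zeta]\le\mathbb E[f]$. A move has length at most $\omega$, and at most $\omega/\sigma$ within a cell. So this removal causes expected travel at most $2\omega\,\mathbb E[f]$.

The drops add up to at most the largest score in $C$. By Lemma 3.4(1), its expectation is at most $(1+\sigma)+(1+\ln k)/\sigma=O(\sigma)$. Finally, the first pick is within distance $d(r,C)+\omega$ of $r$. ∎

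For a group $X$, define
$$\Gamma_i:=\sum_{\text{requests }r\text{ in }X}\begin{cases}2D_i(r,o(r))&\text{if }o(r)\text{ lies in the depth-}(i-1)\text{ node of }r,\\ \omega_{i-1}(r)&\text{otherwise.}\end{cases}$$
By (4), $\Gamma_i$ bounds the final optimal cost of stage $i$ for all values of the noise, whichever requests reach that stage.

**Lemma 3.6.** *Conditioned on the groups and partitions, the requests of $X$ for which Algorithm 1 returns during iteration $i$ have expected total travel $O(\ell\,\Gamma_i)$.*

*Proof.* Condition also on the noise of the earlier stages. This fixes the input of stage $i$, so Lemma 3.2 applies. Below, $t$ ranges over the requests fed to stage $i$. Let $M$ be the matching in its final solution, and let $\Pi$ be the total penalty of that solution.

**Rejected requests.** An augmenting path stays within a node of depth $i-1$, where all penalties are equal. Thus
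$$\sum_{t\text{ rejected}}\omega_{i-1}(r_t)=\Pi\le\Gamma_i .$$
By Lemma 3.5, a rejected request has expected travel $O(\sigma\,\omega_{i-1}(r_t))$. For $i=1$ this uses $\sigma^2\rho(r_t)\le4\sigma\omega_0$. Rejected requests therefore contribute $O(\sigma\Gamma_i)$.

**Distances.** Let $w_-$ be the smallest scale of $W_i$, and put
$$Y:=\sum_{t\text{ accepted}:\ d(r_t,s_t)>w_-}\min\{d(r_t,s_t),w^*\}.$$
Each summand is at most $2w_j$ for some $j\in W_{i-1}\cup W_i$ whose layer gives $r_t$ and $s_t$ different colors. To see this, first suppose that $d(r_t,s_t)\le w^*$, and take $j$ with $w_j<d(r_t,s_t)\le2w_j$. This index is in range, because $d(r_t,s_t)\le\omega_{i-1}(r_t)$ when $i>1$. If $d(r_t,s_t)>w^*$, then $i=1$ and we take $j=-j_0$. Lemma 3.2 now gives
$$\mathbb E[Y]\le4\,|W_{i-1}\cup W_i|\,\Gamma_i=O(\ell\,\Gamma_i).$$

**Leaving clusters.** Call an accepted $t$ *crossing* if $\mathcal P_i$ separates $r_t$ and $s_t$. Define
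$$\mathrm{Out}:=\sum_{t\text{ crossing}}\omega_i(r_t),\qquad\mathrm{In}:=\sum_{t\text{ crossing}}\omega_i(s_t).$$
By Lemma 3.2 for the type layer, crossings between different types contribute at most $2\Gamma_i$ to $\mathbb E[\mathrm{Out}]$. For a crossing between equal types, Lemma 3.4(2) gives $d(r_t,s_t)>\sigma\omega_i(r_t)$. Since $w_-\le\sigma\omega_i(r_t)\le w^*$, such a crossing adds at least $\sigma\omega_i(r_t)$ to $Y$. Hence
$$\sigma\,\mathbb E[\mathrm{Out}]\le2\sigma\Gamma_i+\mathbb E[Y]=O(\ell\,\Gamma_i).$$

**Entering clusters.** The servers $s_t$ are exactly the servers of $M$, and $\omega_i\le\omega_{i-1}$. Using (4) in the last step,
$$\begin{aligned}\mathrm{In}-\mathrm{Out}&=\sum_{t\text{ accepted}}\big(\omega_i(s_t)-\omega_i(r_t)\big)\\&=\sum_{(r,s)\in M}\omega_i(s)-\sum_t\omega_i(r_t)+\sum_{t\text{ rejected}}\omega_i(r_t)\\&\le\sum_{(r,s)\in M}\big(\omega_i(s)-\omega_i(r)\big)+\Pi\ \le\ \Gamma_i .\end{aligned}$$

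An accepted request that returns during iteration $i$ is crossing. By Lemma 3.5, its expected travel is $O(\min\{d(r_t,s_t),w^*\}+\sigma\omega_i(s_t))$. When $d(r_t,s_t)>w^*$, this uses $\sigma^2\rho(r_t)\le4w^*$. Distances not counted in $Y$ are at most $w_-\le\omega_i(s_t)$. So these requests contribute $O(\mathbb E[Y]+\sigma\,\mathbb E[\mathrm{In}])=O(\ell\,\Gamma_i)$. ∎

**Lemma 3.7.** *The sum of $\Gamma_i$ over all groups and stages has expectation $O(\ell\sigma)\cdot\mathsf{OPT}$.*

*Proof.* Fix a request $r$ with $\rho(r)>0$. Let $o:=o(r)$ and $\delta:=d(r,o)$. We show that $r$ contributes $O(\ell\sigma\delta)$ in expectation.

The server $o$ lies outside the group of $r$ with probability $O(\delta/\rho(r))$. This is trivial if $\delta\ge\rho(r)/2$. Otherwise the probability is at most $|\log_2\rho(r)-\log_2\rho(o)|$, and $\rho$ is $1$-Lipschitz. In this event $r$ contributes $\sum_i\omega_{i-1}(r)=O(\sigma\rho(r))$, which gives $O(\sigma\delta)$ in expectation.

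Now condition on groups for which $r$ and $o$ lie together. Each scale occurs in at most two stages. By (3), the terms $E_j(r,o)$ contribute
$$O\Big(j_0\ln k+\sum_{0\le j<2\ell I}\big(1+g_j(r)+g_j(o)\big)\Big)\,\delta=O(\ell\sigma\delta).$$

If $\mathcal P_i$ is the first partition to separate $r$ and $o$, then the penalties of $r$ add up to at most $\sum_{i'\ge i}\omega_{i'}(r)\le2\omega_i(r)$. The penalties and the remaining terms of the $D_i$ are therefore at most
$$O(\sigma)\sum_{i=1}^I(\omega_i(r)+\omega_i(o))\,\mathbf 1[\mathcal P_i\text{ separates }r,o].$$
By Lemma 3.4(3) and (3), this has expectation $O(\sigma)(I+\sigma\ln\ell)\,\delta=O(\ell\sigma\delta)$. ∎

*Proof of Theorem 3.1.* By Lemma 3.5, requests that return in step 1 have no travel. Those that return in step 3 have expected travel $O(\sigma\Delta/k)$ each. Lemmas 3.6 and 3.7 cover the rest. The expected length is thus
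$$O(\ell^2\sigma)\,\Delta=O(\psi(k))\,\Delta .$$

To remove the knowledge of $\Delta$, let $\mathsf{OPT}_t$ be the optimum for the first $t$ requests, which is nondecreasing in $t$. While it is zero, match at zero cost. Afterwards, in round $t$, copy the schedule for the least power of two $\Delta\ge\mathsf{OPT}_t$, simulated from round $1$. Each of these schedules is run only on a fixed prefix whose optimum is at most its $\Delta$. The values of $\Delta$ sum to at most $4\,\mathsf{OPT}$, so Lemma 2.2 gives expected length $O(\psi(k))\cdot\mathsf{OPT}$.

Finally, replace each request by a request at its nearest server. The total displacement is at most $\mathsf{OPT}$. So the optimum at most doubles, and the length of a schedule changes by at most $\mathsf{OPT}$. ∎

### 3.4 Applications

*Proof of Theorem 1.2.* Apply Theorem 3.1 with $k=n$, and then Lemma 2.1. ∎

From now on, $k$ is the separation between predictions. The next lemma adapts the argument of Shin & Vajanopath (2026, Section 3.2) to a random subsample of the predictions.

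**Lemma 3.8.** *For every integer $m\ge1$, there is a schedule of expected length $O(\psi(mk))\cdot(\mathsf{OPT}+\eta/m)$.*

*Proof.* Draw $u$ uniformly from $\{1,\dots,m\}$. Call the rounds $uk,(u+m)k,(u+2m)k,\dots$ *trusted*. Round $0$ is also trusted, with $P_0=\emptyset$ and $\eta_0=0$. The expected total error of the trusted predictions is $\eta/m$.

In a trusted round $a$, output $P_a$. Until the next trusted round $b$, run the schedule of Theorem 3.1 with bound $mk$ on the servers $S\setminus P_a$ and the requests $r_{a+1},\dots,r_{b-1}$. Output its sets together with $P_a$. In the last phase, take $b=n+1$.

Let $C:=\sum_{a<t\le\min\{b,n\}}d(r_t,o(r_t))$. The multiset $P_a+r_{a+1}+\dots+r_{b-1}$ is within distance $\eta_a+C$ of $O_{b-1}$, so it can be matched into $S$ at that cost. If $p\in P_a$ is matched to some $s\ne p$, rematch $p$ to itself, and give $s$ to the element that had $p$, if there is one. This does not increase the cost. Repeating it shows that the optimum of the phase is at most $\eta_a+C$. So, given $u$, the length $T$ of the phase's schedule satisfies $\mathbb E[T]=O(\psi(mk))(\eta_a+C)$.

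If $b\le n$, then by (1) and the triangle inequality, round $b$ adds at most
$$\mathsf{dist}(P_b,\ P_a+r_{a+1}+\dots+r_b)+T\le\eta_b+C+\eta_a+T$$
to the length. Summing over the phases and averaging over $u$ proves the lemma. ∎

*Proof of Theorem 1.1.* For $0\le i\le\lceil\log_2\log_2(2n)\rceil$, take the schedule of Lemma 3.8 with $m_i:=(2k)^{2^i-1}$, and give it weight $(i+1)^2$. Add the prediction-free schedule of Theorem 3.1 with bound $n$, and give it weight $1$. Combine them by Lemma 2.3 and apply Lemma 2.1. The expected cost is at most $24$ times the weighted expected length of any one of these schedules.

The schedule with $i=0$ gives the first term of the theorem, and the prediction-free schedule gives the third. If $\kappa\ge n$, the third term implies the second.

Otherwise, let $i$ be the least index with $m_i\ge\eta/\mathsf{OPT}$. It exists because the last $m_i$ is at least $n$. If $i=0$, the first term implies the second. If $i\ge1$, then
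$$m_ik\le(2k)^{2^i}=(2k\,m_{i-1})^2\le(2\kappa)^2 .$$
Hence $i=O(\log\log\kappa)$, and schedule $i$ has expected length $O(\psi(\kappa))\cdot\mathsf{OPT}$. This gives the second term. ∎

## 4 Conclusion

With one accurate prediction every $k$ rounds, the optimal randomized ratio on general metrics lies between $\Omega(\log k)$ and $(\log k)^{3/2+o(1)}$. The same bounds hold for the classical problem with $n$ in place of $k$. We prove no new lower bound, and whether $O(\log n)$ is achievable remains open.

The bottleneck of our analysis is a metric with about $\sqrt{\log n}$ consecutive scales, each of growth about $\sqrt{\log n}$. At a cut we pay for the growth three times: in the separation probability, in the range of the type layer, and in the search for a server inside a cluster. Avoiding one of these payments is a natural route to a smaller exponent.

## A Further Related Work

**Special Metrics.** Gupta & Lewi (2012) achieve $O(\log n)$ on doubling metrics. Gor et al. (2026) give a near-optimal ratio on hierarchically well-separated trees in terms of the maximum degree. On the line, the known bounds are $O(\log n)$ (Raghvendra, 2018) and $\Omega(\sqrt{\log n})$ (Peserico & Scquizzato, 2023).

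**Other Arrival Models.** The optimal ratio under random arrival order is $\Theta(\log n)$ (Raghvendra, 2016). For i.i.d. requests, constant ratios were obtained by Bansal et al. (2026), Fakcharoenphol et al. (2026), and Fan & Kang (2026).

**Predictions.** Ali (2026) studies how robustness deteriorates as consistency approaches $1$, with a prediction in every round. For well-separated predictions, Shin & Vajanopath (2026, Appendix D) sketch an $\Omega(\log(k+k\eta))$ lower bound on instances with $\mathsf{OPT}=1$ and $\eta\le2(n/k-1)$. The second term of Theorem 1.1 is polynomial in this quantity.

## B Combination Algorithm

*Proof of Lemma 2.2.* Suppose that the schedule switches from $A$ to $A'$ in round $t$. By (1),
$$\mathsf{dist}(A'_t,A_{t-1}+r_t)\le\mathsf{len}_t(A')+\mathsf{len}_{t-1}(A).$$
Charge the first term to the interval that begins, and the second to the interval that ends. Interval $i$ is then charged at most $\mathsf{len}_{t_i}(A^{(i)})$ for its beginning and its remaining rounds together. It is charged at most the same amount again for its end. ∎

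*Proof of Lemma 2.3.* In round $t$, round each positive number $\nu_i\,\mathsf{len}_t(A^{(i)})$ up to a power of two, leaving zeros unchanged. Let $v_t$ be the least rounded value. Copy the schedule of least index that attains it.

Rounded values never decrease. So $v_t$ is nondecreasing, and while $v_t$ stays equal to some $v$, the chosen index is nondecreasing too. During that time, each schedule $A^{(i)}$ is copied on at most one interval, at the end of which its length is at most $v/\nu_i$.

By Lemma 2.2, the total length is at most $\sum_v\sum_i2v/\nu_i\le12v^*$, where $v^*$ is the last value of $v_t$. Finally, $v^*\le2\min_i\nu_i\,\mathsf{len}(A^{(i)})$. ∎

## C Other Deferred Proofs

*Proof of Lemma 2.1.* Let $S_{t-1}$ be the set of servers used before round $t$. Take a least-cost perfect matching between $S_{t-1}+r_t$ and $A_t$ in which every server of $S_{t-1}\cap A_t$ is paired with itself. The partner $s$ of $r_t$ is then unused. Match $r_t$ to it, so that $S_t=S_{t-1}+s$. We obtain
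$$d(r_t,s)+\mathsf{dist}(S_t,A_t)\le\mathsf{dist}(S_{t-1}+r_t,A_t)\le\mathsf{dist}(S_{t-1},A_{t-1})+\mathsf{dist}(A_{t-1}+r_t,A_t).$$
Summing over $t$ and using $S_0=A_0=\emptyset$ proves the lemma. ∎
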